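\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\RS}{\widehat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\title{No wandering sets of positive area in Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a measurable subset of the Julia set of a rational map has zero area if its forward images are pairwise disjoint. The same holds for every transcendental entire or meromorphic function, for sets of points with bounded orbits. This removes the injectivity hypothesis from a theorem of Sullivan and, on bounded orbits, from Lim's conservativity theorem. In particular, the Julia set of a rational map contains no wandering continuum of positive area, which answers a question of Lim.
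\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f$ is a rational map of degree at least two or a transcendental meromorphic function on $\C$, possibly entire. Its Julia set is $J$. A set $X$ on which all iterates are defined is \emph{wandering} if the sets $f^n(X)$, $n\ge0$, are pairwise disjoint. Put
\[
J_b=\begin{cases}
J&\text{if $f$ is rational,}\\
\{z\in J:\ (f^n(z))_{n\ge0}\text{ is defined and bounded in }\C\}&\text{if $f$ is transcendental.}
\end{cases}
\]
Julia sets can have positive area, even for quadratic polynomials \cite{BC,AL}. The measurable counterpart of the wandering domain problem asks whether a wandering set can carry some of this area.

\subsection*{Previous results}
The known general results assume that $f$ is \emph{injective} on every $f^n(X)$.

Under this assumption, Sullivan \cite[Theorem 2]{Sul} proved that a measurable wandering subset of a rational Julia set has zero area. In 2026, Ye \cite{Ye} found a proof of the no-wandering-domain theorem based on hyperbolic area. Developing that method, Prochorov, Rempe and Waterman \cite[Theorem 1.3]{PRW} extended the theorem on injective wandering sets to relatively compact orbits of arbitrary holomorphic maps. Petersen \cite{Pet} applied the method to nested little Julia sets.

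Lim \cite[Theorem A]{Lim} then proved a conservativity theorem for rational and entire $f$. Suppose that $f$ is injective on a forward invariant measurable set $E\subset J$, and that $E\subset J_b$ if $f$ has infinitely many singular values. Then $X\setminus\bigcup_{n\ge1}f^n(X)$ has zero area for each measurable $X\subset E$, and almost every point of $E$ is recurrent and lies in the postsingular set.

Lim also showed that certain wandering continua are eventually mapped injectively, and so have zero area \cite[\S1.2]{Lim}. This covers Julia continua of entire functions with finitely many singular values. For other entire functions it covers those whose orbit is bounded and eventually avoids the singular set. The topological argument does not apply to rational maps, and Lim asks whether a rational Julia set can contain a wandering continuum of positive area \cite[\S1.4]{Lim}.

\subsection*{New results}
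We show that neither injectivity nor connectedness is needed.

\begin{theorem}\label{main}
Every measurable wandering subset of $J_b$ has zero area. In particular, the Julia set of a rational map contains no wandering set of positive area.
\end{theorem}

There is no hypothesis on the critical orbits or the singular values, and $J$ may be the whole sphere. The restriction to bounded orbits cannot be dropped: Lyubich \cite{Lyu} showed that $e^z$, whose Julia set is the plane, has a wandering set of positive area. Thus the one case of Lim's theorem that we do not treat, unbounded orbits of finite-type entire functions, is a case where injectivity cannot be removed.

The first corollary is immediate and answers Lim's question.

\begin{corollary}\label{continua}
Every wandering continuum in the Julia set of a rational map has zero area. If $f$ is transcendental, almost every point of a wandering continuum in $J$ has an unbounded orbit.
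\end{corollary}

The second is the conservativity theorem without injectivity.

\begin{corollary}\label{conservative}
Let $X\subset J_b$ be measurable. For almost every $x\in X$, the set of integers
\[
\mathcal T(x)=\{a-b:\ a,b\ge0,\ f^a(x)\in f^b(X)\}
\]
is unbounded above and below.
\end{corollary}

Suppose $X$ lies in a forward invariant set on which $f$ is injective, and let $k>0$. Then $k\in\mathcal T(x)$ means $f^k(x)\in X$, and $-k\in\mathcal T(x)$ means $x\in f^k(X)$. So Corollary \ref{conservative} contains Lim's conservativity and recurrence statements on $J_b$.

\begin{corollary}\label{rational}
Let $f$ be rational.
\begin{enumerate}
\item[(a)] Almost every point of a measurable wandering subset of $\RS$ lies in the basin of an attracting (possibly superattracting) or parabolic cycle.
\item[(b)] For every $x\in J$, the set of $y\in J$ such that the spherical distance between $f^n(x)$ and $f^n(y)$ tends to $0$ has zero area.
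\end{enumerate}
\end{corollary}

For interval maps, results of this kind are due to Blokh and Lyubich \cite{BL} and to Bruin and Jim\'enez L\'opez \cite{BJ}.

\subsection*{Method}
Like Ye, we use that a sphere with $q$ punctures has hyperbolic area $2\pi(q-2)$. The earlier arguments transport this area by $f$, which requires injectivity. We use it only for counting.

Suppose $f$ is rational and $X\subset J$ is wandering with positive area. Puncture the sphere at a set $Q_N$ of $O(N)$ points containing the critical values of $f^N$. For some $n\le N$, the set $f^n(X)$ has bounded hyperbolic area. It follows that, for almost every $z\in X$, the point $f^n(z)$ lies in an isolated cluster of punctures, and $f^n(X)$ has almost full density at the scale of the cluster (\S\ref{count}). A first entry argument, in the spirit of real one-dimensional dynamics \cite{BL}, shows that the cluster pulls back to $z$ with bounded degree (\S\ref{entry}). But the points lying in isolated clusters of any given set have small total area (\S\ref{end}).

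For transcendental $f$ there may be infinitely many singular values. In \S\ref{trans} we show that $O(N)$ points still control all inverse branches along orbits of length at most $N$ near a given compact invariant set. That section is not needed for rational maps.

\section{Preliminaries}

We regard $J$ as a closed subset of $\RS$. It is perfect, and repelling periodic points are dense in it \cite{Mil,Ber}. Fix a nonempty compact set $\Lambda\subset J_b$ with $f(\Lambda)\subset\Lambda$.

The distance $d$, diameters, and discs $B(x,r)$ refer to the spherical metric $|dz|/(1+|z|^2)$. Euclidean discs are written $D(a,r)$, with $\D_r=D(0,r)$ and $\D=\D_1$. Hyperbolic metrics have curvature $-1$. Sequences are indexed by an integer $N$ that tends to infinity, possibly along a subsequence.

\begin{proposition}\label{punctures}
There are an open set $V\supset\Lambda$ whose closure is a compact subset of the domain of $f$, constants $C,\theta>0$, and finite sets $Q_N\subset\RS$ with $3\le\#Q_N\le CN$ for $N\ge1$, such that the following hold.
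\begin{enumerate}
\item[(a)] $\sup_{y\in\RS}d(y,Q_N)\to0$.
\item[(b)] Suppose that $0\le l\le N$, that $x,f(x),\dots,f^l(x)\in V$, and that $y=f^l(x)\notin Q_N$. Then there is a holomorphic map $g\colon B(y,\theta\, d(y,Q_N))\to\RS$ with $g(y)=x$ and $f^l\circ g=\mathrm{id}$. In particular, $x$ is not a critical point of $f^l$.
\end{enumerate}
\end{proposition}

Property (b) survives enlarging $Q_N$, so (a) can always be arranged by adding the first $N+2$ terms of a dense sequence of distinct points. If $f$ is rational, (b) holds with $V=\RS$, $\theta=1$, and $Q_N$ the set of critical values of $f,\dots,f^N$, which has at most $(2\deg f-2)N$ points. The transcendental case is proved in \S\ref{trans}.

The next lemma is a form of the standard shrinking lemma; compare \cite{LM}. The iterates in it are assumed to be defined on the sets to which they are applied.

\begin{lemma}\label{shrink}
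Let $l_N\ge0$ be integers.
\begin{enumerate}
\item[(a)] If $x_N\in J$ and $\diam f^{l_N}(B(x_N,\eps_N))\to0$, then $\eps_N\to0$.
\item[(b)] Let $g_N\colon\D\to\RS$ be holomorphic, with $\diam f^{l_N}(g_N(\D))\to0$ and $d(g_N(0),J)\to0$. Then $\diam g_N(\D_{1/2})\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
An open set $W$ meeting $J$ contains points of two different cycles. Hence $\diam f^l(W)$ is bounded below independently of $l$. This gives (a), by compactness of $J$.

For (b), suppose that $\diam g_N(\D_{1/2})$ is bounded below along a subsequence. Take two disjoint finite unions of cycles, each with at least three points. For large $N$ the set $f^{l_N}(g_N(\D))$ misses one of them, and then so does $g_N(\D)$. By Montel's theorem a subsequence of $g_N$ converges to a map $g$. It is nonconstant and $g(0)\in J$. By Hurwitz's theorem the sets $g_N(\D)$ contain a fixed neighbourhood of $g(0)$, contradicting the first paragraph.
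\end{proof}

A \emph{zoom} at $x\in\RS$ of \emph{scale} $r>0$ is a M\"obius map $\psi(w)=T(rw)$, where $T$ is a rotation of the sphere with $T(0)=x$. A \emph{zoom sequence} is a sequence of zooms whose scales tend to $0$. We have $d(\psi(w),\psi(w'))\le r|w-w'|$. Along a zoom sequence, the ratio of the two sides tends to $1$ uniformly on bounded sets. Convergence of compact sets will refer to the Hausdorff metric of $\RS$.

\begin{lemma}\label{lift}
Let $\psi_N$ be a zoom sequence with $\psi_N^{-1}(Q_N)\to Z$, and let $A\subset\C\setminus Z$ be compact. There is $\tau>0$ with the following property.

Suppose that $a_N\in A$, that $0\le l_N\le N$, and that $x_N,f(x_N),\dots,f^{l_N}(x_N)=\psi_N(a_N)$ all lie in $V$. Then for large $N$ there is a univalent map $g_N\colon D(a_N,2\tau)\to\RS$ with
\[
g_N(a_N)=x_N,\qquad f^{l_N}\circ g_N=\psi_N.
\]
If moreover $0\le j_N\le l_N$ and $d(f^{j_N}(x_N),J)\to0$, then $\diam f^{j_N}(g_N(D(a_N,\tau)))\to0$.
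\end{lemma}

\begin{proof}
Let $r_N$ be the scale of $\psi_N$. There is $c>0$ such that $d(\psi_N(a),Q_N)\ge cr_N$ for all $a\in A$ and large $N$. Take $2\tau=\theta c$ and apply Proposition \ref{punctures}(b). The last assertion is Lemma \ref{shrink}(b) for the maps $f^{j_N}\circ g_N$.
\end{proof}

We say that measurable sets $Y_N$ \emph{fill} an open set $G\subset\C$ if $\area(A\setminus Y_N)\to0$ for every compact $A\subset G$. We use the following elementary facts.
\begin{itemize}
\item Filling is a local property, and it suffices to fill an open subset of full measure in $G$.
\item If $Y_N$ and $Y_N'$ fill the same nonempty open set, then $Y_N\cap Y_N'\neq\emptyset$ for large $N$.
\item If $z$ is a density point of $X$ and $\phi_N$ is a zoom sequence at $z$, then the sets $\phi_N^{-1}(X)$ fill $\C$.
\end{itemize}

\begin{lemma}\label{fill}
Suppose that $Y_N$ fill $\C$, and that holomorphic functions $u_N$ on a domain $G$ converge locally uniformly to a nonconstant function $u$. Then $u_N^{-1}(Y_N)$ fill $G$, and $u_N(G\cap Y_N)$ fill $u(G)$.
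\end{lemma}

\begin{proof}
Let $u'(a)\ne0$. On a small disc about $a$, the maps $u_N$ with $N$ large are uniformly bi-Lipschitz and uniformly bounded, and their images contain a fixed disc about $u(a)$. So the two sequences fill neighbourhoods of $a$ and $u(a)$ respectively. These neighbourhoods cover all but countably many points of $G$ and of $u(G)$.
\end{proof}

\section{Counting with hyperbolic area}\label{count}

Suppose that Theorem \ref{main} is false. The set $J_b$ is a countable union of compact forward invariant sets: $J$ itself if $f$ is rational, and the sets $\{z\in J:|f^n(z)|\le k\text{ for all }n\ge0\}$ otherwise. So we may choose $\Lambda$ to contain a compact wandering set $X$ of positive area. We keep this assumption until the end of \S\ref{end}, and write
\[
X_j=f^j(X),\qquad z_j=f^j(z).
\]

By Gauss--Bonnet, $\RS\setminus Q_N$ has hyperbolic area at most $2\pi CN$. The sets $X_0,\dots,X_N$ are disjoint. We can therefore fix $n=n(N)\in\{0,\dots,N\}$ such that
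\begin{equation}\label{areabound}
X_n\setminus Q_N\text{ has area at most $2\pi C$ in the hyperbolic metric of }\RS\setminus Q_N.
\end{equation}
Let $X^*$ be the set of density points of $X$ whose orbits avoid the countable set $\bigcup_NQ_N$. It has full measure in $X$. Note that $n(N)$ is chosen independently of any point of $X^*$.

\begin{proposition}\label{cluster}
Let $z\in X^*$. Every sequence of integers $N\to\infty$ has a subsequence along which there is a zoom sequence $\psi_N$ at the points $z_{n}$ such that
\begin{enumerate}
\item[(a)] $\psi_N^{-1}(Q_N)$ converges to a finite set $Z$ with $\emptyset\ne Z\cap\C\subset\D$;
\item[(b)] the sets $Y_N=\psi_N^{-1}(X_n)$ fill $\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a zoom $\psi_N$ at $z_n$ such that the points of $\psi_N^{-1}(Q_N)$ closest to $0$ have modulus $1$. By Proposition \ref{punctures}(a), the scales tend to $0$. Pass to a subsequence along which $\psi_N^{-1}(Q_N)$ converges to a compact set $Z$. Then $Z$ misses $\D$, meets $\partial\D$, and contains $\infty$. Let $\Omega\subset\C$ be the component of $\RS\setminus Z$ containing $0$.

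\smallskip
\emph{Step 1: the sets $Y_N$ fill $\Omega$.}
Let $w\in\Omega$, let $A\subset\Omega$ be a path from $0$ to $w$, and take $\tau$ from Lemma \ref{lift}. Choose $a_0=0,a_1,\dots,a_p=w$ in $A$ with $|a_{i+1}-a_i|<\tau$, and put $G_i=D(a_i,\tau)$.

For large $N$ there are univalent maps $g_N^i\colon G_i\to\RS$, $0\le i\le p$, with
\[
f^n\circ g_N^i=\psi_N,\qquad g_N^0(0)=z,\qquad g_N^{i+1}(a_{i+1})=g_N^i(a_{i+1}),
\]
and
\begin{equation}\label{shadow}
\max_{0\le j\le n}\ \sup_{\zeta\in G_i}d\bigl(f^j(g_N^i(\zeta)),z_j\bigr)\to0 .
\end{equation}
For $i=0$ this is Lemma \ref{lift} with $x_N=z$, where $j_N$ is an index realizing the maximum. If \eqref{shadow} holds for $i$, then the orbit of $x_N=g_N^i(a_{i+1})$ up to time $n$ stays within distance $o(1)$ of the orbit of $z$, which lies in $\Lambda$. It therefore stays in $V$, and Lemma \ref{lift} gives $g_N^{i+1}$ and \eqref{shadow} for $i+1$. The maps $g_N^i$ and $g_N^{i+1}$ agree near $a_{i+1}$, since both invert the same germ of $\psi_N^{-1}\circ f^n$.

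Let $\phi_N$ be the zoom at $z$ with $(\phi_N^{-1}\circ g_N^0)'(0)=1$. By \eqref{shadow} and Cauchy's estimate, its scale tends to $0$. Also by \eqref{shadow}, the univalent maps $u_N^i=\phi_N^{-1}\circ g_N^i$ omit $\infty$ for large $N$.

By Koebe's theorem, a subsequence of $u_N^0$ converges on $G_0$ to a univalent function. If $u_N^i$ converges to a univalent function, then $u_N^{i+1}(a_{i+1})$ converges and $(u_N^{i+1})'(a_{i+1})$ has a nonzero limit, so Koebe's theorem applies to $u_N^{i+1}$. Hence a subsequence of $u_N^p$ has a univalent limit on $G_p$. Now
\[
(u_N^p)^{-1}\bigl(\phi_N^{-1}(X)\bigr)\subset Y_N,
\]
so by Lemma \ref{fill} the sets $Y_N$ fill $G_p$ along this subsequence. The argument can be started from any subsequence, so the whole sequence fills $G_p$. This proves Step 1.

\smallskip
\emph{Step 2: $Z$ is finite.}
Suppose not. Let $\lambda_N$ and $\lambda_\Omega$ be the hyperbolic densities of $\RS\setminus\psi_N^{-1}(Q_N)$ and of $\Omega$. For $w\in\Omega$, take universal coverings $\pi_N\colon\D\to\RS\setminus\psi_N^{-1}(Q_N)$ with $\pi_N(0)=w$. They omit three points that converge to distinct points of $Z$, so they form a normal family. By Hurwitz's theorem a nonconstant limit omits $Z$, and hence maps into $\Omega$. The Schwarz lemma gives
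\[
\liminf\lambda_N(w)=\liminf 2/|\pi_N'(0)|\ge\lambda_\Omega(w).
\]
By Step 1, along a subsequence the indicator functions of $Y_N$ tend to $1$ almost everywhere in $\Omega$. Fatou's lemma and \eqref{areabound} now give
\[
\int_\Omega\lambda_\Omega^2\,dA\le2\pi C.
\]
A hyperbolic Riemann surface of finite area is a compact surface with finitely many points removed. The inclusion $\Omega\to\RS$ is injective, so it extends holomorphically over these points, and the extension is onto. Hence $\RS\setminus\Omega$ is finite, a contradiction.

\smallskip
Thus $\Omega=\RS\setminus Z$, and the sets $Y_N$ fill $\C$. Multiplying all the scales by a large constant, we obtain $Z\cap\C\subset\D$.
\end{proof}

\section{The first entry argument}\label{entry}

We need a standard estimate on the shape of pullbacks of bounded degree.

\begin{lemma}\label{shape}
For $t\ge4$ and $M\ge1$ there is a number $\alpha=\alpha(t,M)>0$, with $\alpha(t,M)\to0$ as $t\to\infty$, for which the following holds.

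Let $W_N\subset\RS$ be simply connected domains with $\diam W_N\to0$. Let $F_N\colon W_N\to\D_t$ be proper holomorphic maps of degree at most $M$, with all critical values in $\D$. Let $x_N\in F_N^{-1}(\D_2)$, and let $\phi_N$ be a zoom at $x_N$ of the largest scale for which $\phi_N(\D)\subset W_N$. Then $F_N^{-1}(\D_2)\subset\phi_N(\D_\alpha)$ for large $N$, and every subsequential limit of $F_N\circ\phi_N$ on $\D$ is nonconstant.
\end{lemma}

\begin{proof}
For large $N$ we have $\phi_N^{-1}(W_N)\subset\C$. Let $R_N\colon\D\to\phi_N^{-1}(W_N)$ be a Riemann map fixing $0$. By the Schwarz lemma and Koebe's theorem, $1\le|R_N'(0)|\le4$.

The map $b_N=F_N\circ\phi_N\circ R_N$ is $t$ times a finite Blaschke product. The set $\{|b_N|>3\}\subset\D$ is connected by the maximum principle, and it is an unbranched cover of $\{3<|w|<t\}$. So it is an annulus of modulus at least $\log(t/3)/(2\pi M)$. It separates $\partial\D$ from the set $\{|b_N|\le3\}$, which contains $0$. By Gr\"otzsch's modulus theorem,
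\[
\{|b_N|\le3\}\subset\overline{\D}_\beta,
\]
where $\beta=\beta(t,M)\in(0,1)$ tends to $0$ as $t\to\infty$. Koebe's growth theorem gives the first assertion with $\alpha=5\beta/(1-\beta)^2$.

Any subsequence has a further subsequence along which $R_N\to R$ and $b_N\to b$, with $R$ univalent. We have $|b(0)|\le2$, and $|b(\zeta)|\ge3$ for $\beta<|\zeta|<1$. So $b$ is nonconstant. Near $0$, the maps $F_N\circ\phi_N$ converge to $b\circ R^{-1}$.
\end{proof}

Let $\mathcal C$ be the finite set of critical points of $f$ in $\overline V$. Let $\kappa=\#\mathcal C$, let $\nu$ be the largest local degree of $f$ on $\overline V$, and put
\[
M=\nu^{\kappa+1}.
\]
Cover $\Lambda$ by finitely many small charts in which $f$ is a power map. We obtain $\eta_0>0$ with the following property.

\begin{enumerate}
\item[(L)] Let $x\in\Lambda$, and let $W'\ni f(x)$ be a simply connected domain of diameter at most $\eta_0$. Then the component $W$ of $f^{-1}(W')$ containing $x$ is simply connected, $\overline W\subset V$, and $\diam W<1/2$. The map $f\colon W\to W'$ is proper of degree at most $\nu$, and has degree one if $W\cap\mathcal C=\emptyset$.
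\end{enumerate}

\begin{proposition}\label{degree}
Let $z$ and $\psi_N$ be as in Proposition \ref{cluster}, and fix $t\ge4$. Let $W$ be the component of $f^{-n}(\psi_N(\D_t))$ containing $z$. Along a further subsequence, $W$ is simply connected, $\diam W\to0$, and
\[
\psi_N^{-1}\circ f^n\colon W\to\D_t
\]
is proper of degree at most $M$, with all critical values in $\D$.
\end{proposition}

\begin{proof}
For large $N$ we have $\psi_N(\overline\D_t)\subset V$ and
\begin{equation}\label{gap}
\emptyset\ne\psi_N^{-1}(Q_N)\cap\overline\D_t\subset\D .
\end{equation}
Let $m=m(N)\le n$ be the \emph{least} nonnegative integer with $z_m\in\psi_N(\D_2)$. We prove the assertions with $m$ in place of $n$, and then show that $m=n$.

Put $W_m=\psi_N(\D_t)$. For $0\le j<m$, let $W_j$ be the component of $f^{-1}(W_{j+1})$ containing $z_j$. Set
\[
F_j=\psi_N^{-1}\circ f^{m-j}\colon W_j\to\D_t,\qquad W_j^*=F_j^{-1}(\D_2).
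\]
Then $z_j\in W_j^*$. All these objects, and the indices below, depend on $N$. Call $j<m$ \emph{critical} if $W_j\cap\mathcal C\ne\emptyset$. Let $j_0\ge0$ be the least index such that $[j_0,m)$ contains at most $\kappa+1$ critical indices.

Suppose that $j\ge j_0$ and that $W_{j+1},\dots,W_m$ have diameter at most $\eta_0$. By (L), $W_j$ is simply connected, $F_j$ is proper of degree at most $M$, and $\overline{W_j},\dots,\overline{W_m}\subset V$. By Proposition \ref{punctures}(b) and \eqref{gap},
\begin{equation}\label{critvalues}
\text{every critical point of $f^{m-j}$ in $\overline{W_j}$ is mapped by $f^{m-j}$ into $\psi_N(\D)$.}
\end{equation}

\smallskip
\emph{Step 1: $\max_{j_0\le j\le m}\diam W_j\to0$.}
Otherwise there is $\eta\in(0,\eta_0]$ such that, along a subsequence, some $j\in[j_0,m]$ has $\diam W_j>\eta$. Take the largest such $j$. For large $N$ we have $j<m$, and the preceding paragraph applies. By \eqref{critvalues}, $\partial W_j$ is a smooth Jordan curve that covers $\partial W_m$ with degree at most $M$. By Lemma \ref{shrink}(a), $d(z_j,\partial W_j)\to0$.

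Take $\tau$ from Lemma \ref{lift} for $A=\partial\D_t$. Starting at a point nearest to $z_j$, cut $\partial W_j$ into a bounded number of consecutive arcs, each mapped by $\psi_N^{-1}\circ f^{m-j}$ to a path of length less than $\tau$. Apply Lemma \ref{lift} with $x_N$ the initial point of one of these arcs and $l_N=m-j$. By uniqueness of path lifting, the arc lies in $g_N(D(a_N,\tau))$. Hence an arc that starts at distance $o(1)$ from $z_j\in J$ has diameter $o(1)$.

By induction on the arcs, all of $\partial W_j$ is within distance $o(1)$ of $z_j$. Since $\diam W_j<1/2$ by (L), the domain $W_j$ lies in a hemisphere. Thus $\diam W_j\to0$, a contradiction.

\smallskip
Consequently Lemma \ref{shape} applies to $F_j$ for any choice of $j=j(N)\in[j_0,m]$.

\smallskip
\emph{Step 2: $j_0=0$ for large $N$.}
Otherwise, along a subsequence, $[j_0,m)$ contains exactly $\kappa+1$ critical indices. So there are $i<j$ in $[j_0,m)$ such that $W_i$ and $W_j$ contain the same point $c\in\mathcal C$. We may assume that $c$ does not depend on $N$. By \eqref{critvalues}, $F_i(c),F_j(c)\in\D$.

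Fix a rotation $T$ with $T(0)=c$. For $k\in\{i,j\}$, let $s_k$ be the largest number with $T(\D_{s_k})\subset W_k$. By the Schwarz lemma, $|F_k(T(s_kw))-F_k(c)|\le2t|w|$ for $w\in\D$. Together with Lemma \ref{shape}, this gives
\begin{equation}\label{round}
T(\D_{s_k/(2t)})\subset W_k^*\subset T(\D_{\alpha s_k}),\qquad k\in\{i,j\}.
\end{equation}
Pass to a subsequence along which $s_i/s_j$ converges in $[0,\infty]$. There are three cases.

\emph{Case $s_i/s_j\to0$.} By \eqref{round}, $z_i\in W_i^*\subset W_j^*$ for large $N$. Hence
\[
z_{m-(j-i)}=f^{m-j}(z_i)\in\psi_N(\D_2).
\]
This contradicts the minimality of $m$.

\emph{Case $s_i/s_j\to\infty$.} By \eqref{round}, $f^{j-i}(W_i^*)\subset W_j^*\subset W_i^*$ for large $N$. By Montel's theorem, the small open set $W_i^*$ lies in the Fatou set. This contradicts $z_i\in J$.

\emph{Case of a finite positive limit.} By Lemma \ref{shape}, we may assume that both maps $w\mapsto F_k(T(s_kw))$ converge on $\D$ to nonconstant functions. Since the sets $Y_N$ fill $\C$, Lemma \ref{fill} shows that both sequences
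\[
\{w:\ T(s_jw)\in F_i^{-1}(Y_N)\},\qquad \{w:\ T(s_jw)\in F_j^{-1}(Y_N)\}
\]
fill a fixed disc about $0$. So for large $N$ there is a point $x$ with $f^{m-i}(x)\in X_n$ and $f^{m-j}(x)\in X_n$. Then $f^{m-i}(x)\in X_n\cap X_{n+j-i}$. This contradicts the assumption that $X$ is wandering.

\smallskip
\emph{Step 3: $m=n$ along a subsequence.}
Apply Lemma \ref{shape} to $F_0$ with $x_N=z$. We get a zoom sequence $\phi_N$ at $z$ such that, along a subsequence, $F_0\circ\phi_N$ converges on $\D$ to a nonconstant function $u$. The sets $\phi_N^{-1}(X)$ fill $\C$, and
\[
(F_0\circ\phi_N)\bigl(\D\cap\phi_N^{-1}(X)\bigr)\subset\psi_N^{-1}(X_m).
\]
By Lemma \ref{fill}, the sets $\psi_N^{-1}(X_m)$ fill $u(\D)$. So do the sets $Y_N=\psi_N^{-1}(X_n)$. Hence $X_m\cap X_n\ne\emptyset$ for large $N$, which forces $m=n$ and $W_0=W$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{end}

For $\Gamma\subset\RS$ and $0<\eps<1/4$, let $I_\eps(\Gamma)$ be the set of $z\in\RS$ for which there is $s\in(0,1)$ with
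\begin{equation}\label{isolated}
\emptyset\ne\Gamma\cap B(z,s)\subset B(z,\eps s).
\end{equation}

\begin{lemma}\label{small}
The outer spherical area of $I_\eps(\Gamma)$ is at most $C_0\eps^2$, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
By the Vitali covering lemma, there are countably many pairs $(x_i,s_i)$ satisfying \eqref{isolated} such that the discs $B(x_i,\eps s_i)$ are disjoint and the discs $B(x_i,5\eps s_i)$ cover $I_\eps(\Gamma)$.

The discs $B(x_i,s_i/4)$ are also disjoint. Indeed, suppose that two of them meet, with $i\ne j$ and $s_j\le s_i$. Then $B(x_j,\eps s_j)\subset B(x_i,s_i)$. The disc $B(x_j,\eps s_j)$ contains a point of $\Gamma$, and by \eqref{isolated} that point also lies in $B(x_i,\eps s_i)$. This is impossible.

Hence $\sum s_i^2$ is bounded by an absolute constant, and the lemma follows.
\end{proof}

Put $\Gamma_N=f^{-n(N)}(Q_N)$. Fix $\eps\in(0,1/4)$. Since $M$ does not depend on $t$, we can choose $t\ge4$ with $\alpha=\alpha(t,M)<\eps/2$.

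Let $z\in X^*$. Given any sequence of integers $N\to\infty$, pass to a subsequence as in Propositions \ref{cluster} and \ref{degree}. Apply Lemma \ref{shape} to $F=\psi_N^{-1}\circ f^n\colon W\to\D_t$ with $x_N=z$. As $F$ is onto, \eqref{gap} gives
\[
\emptyset\ne\Gamma_N\cap W\subset F^{-1}(\D)\subset\phi_N(\D_\alpha)\subset\phi_N(\D)\subset W.
\]
Write $\phi_N(\D)=B(z,s)$. For large $N$ we have $s<1$ and $\phi_N(\D_\alpha)\subset B(z,\eps s)$. So $z\in I_\eps(\Gamma_N)$ along the subsequence.

The original sequence was arbitrary. Therefore every $z\in X^*$ belongs to $I_\eps(\Gamma_N)$ for \emph{all} sufficiently large $N$. By Lemma \ref{small}, each $I_\eps(\Gamma_N)$ lies in a measurable set of spherical area at most $C_0\eps^2$. By Fatou's lemma, $X^*$ has spherical area at most $C_0\eps^2$. Since $\eps$ was arbitrary, $X$ has zero area, contrary to our assumption.

This proves Theorem \ref{main} for rational maps, and reduces the transcendental case to Proposition \ref{punctures}. \qed

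\section{Proposition \ref{punctures} for transcendental maps}\label{trans}

In this section distances are Euclidean, and $n$ is again a free index. Near $\Lambda$ the map $f$ need not be a branched covering, so it may contract the hyperbolic metrics of the relevant punctured planes. Prochorov, Rempe and Waterman \cite[\S3]{PRW} use subharmonicity to bound the integral of this defect. We need a pointwise inequality. We obtain it by adding a bounded amount of positive curvature at each step, and we then replace that curvature by finitely many punctures.

Let $V_s$ be the open $s$-neighbourhood of $\Lambda$. Since $\Lambda$ contains no poles, we can choose $\delta>0$ such that $K=\overline{V_{4\delta}}$ contains no poles. Put $V=V_\delta$. Let $\chi\colon\C\to[0,1]$ be smooth, equal to $1$ on $V_{3\delta}$, and compactly supported in $V_{4\delta}$.

Let $P_0\subset\C$ be a finite set with at least two points that contains $f(c)$ for every critical point $c\in K$. Put
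\[
P_{n+1}=P_0\cup f(P_n\cap K),\qquad E_n=K\cap f^{-1}(P_{n+1}).
\]
Then $\#P_n\le(n+1)\#P_0$. The set $E_n$ is finite, and contains $P_n\cap K$ and all critical points in $K$.

Let $\lambda_n\ge\lambda_0$ be the hyperbolic density of $\C\setminus P_n$. Near a puncture $e$, such a density is comparable to $1/(|x-e|\log(1/|x-e|))$. This behaviour is preserved under pullback by a nonconstant holomorphic map. Hence there are constants $b>0$ and $L_n<\infty$ such that
\begin{gather}
\lambda_0\ge b\ \text{ on }K\setminus P_0,\qquad(\lambda_0\circ f)|f'|\ge b\ \text{ on }K\setminus f^{-1}(P_0),\label{lower}\\
\lambda_n\le L_n\,(\lambda_{n+1}\circ f)|f'|\ \text{ on }K\setminus E_n.\label{cusps}
\end{gather}

\subsection*{Step 1: metrics whose area grows linearly}
Put $H=b^2+16\delta^{-4}b^{-2}$. Define $h_0=0$ and
\[
h_{n+1}(y)=\sum_{x\in K,\ f(x)=y}\frac{\chi(x)\,(h_n(x)+H)}{|f'(x)|^2},\qquad y\in\C\setminus P_{n+1}.
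\]
By induction, $h_n$ is smooth and nonnegative on $\C\setminus P_n$. The number of terms in the sum is bounded. So \eqref{lower} and \eqref{cusps} show, again by induction, that each function $h_n/\lambda_n^2$ is bounded. A change of variables gives $\int h_{n+1}\,dA=\int\chi\,(h_n+H)\,dA$, and hence
\begin{equation}\label{hmass}
\int h_n\,dA\le nH\area(K).
\end{equation}

Consider on $\C\setminus P_n$ the equation
\[
\Delta u=\lambda_n^2(e^{2u}-1)-h_n.
\]
The constant $0$ is a subsolution, and a large constant is a supersolution. On each domain of a smooth exhaustion, the method of sub- and supersolutions \cite{Sat} gives a solution between these two constants. Interior elliptic estimates then give a bounded smooth solution $u\ge0$ on $\C\setminus P_n$. Put $\rho_n=e^u\lambda_n$. Since $\Delta\log\lambda_n=\lambda_n^2$, we have
\begin{equation}\label{liouville}
\Delta\log\rho_n=\rho_n^2-h_n,\qquad \rho_n\ge\lambda_n,\qquad\sup\rho_n/\lambda_n<\infty .
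\end{equation}

The function $\Delta u=\rho_n^2-\lambda_n^2-h_n$ is integrable, and its integral is zero. To see this, fix a smooth function $\xi\colon\mathbb R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For large $k$, let $\xi_k(y)$ equal $\xi(k^{-1}\log|y-p|)$ near each $p\in P_n$, equal $\xi(k^{-1}\log|y|)$ near $\infty$, and equal $1$ elsewhere. Then $\xi_k\to1$ pointwise and $\int|\Delta\xi_k|\,dA=O(1/k)$. Since $u$ is bounded, $\int\xi_k\Delta u\,dA=\int u\Delta\xi_k\,dA\to0$, as claimed.

By Gauss--Bonnet and \eqref{hmass}, there is therefore a constant $C_1$ such that, for $N\ge1$,
\begin{equation}\label{mass}
\int(\rho_N^2+h_N)\,dA=2\pi(\#P_N-1)+2\int h_N\,dA\le C_1N.
\end{equation}

\subsection*{Step 2: $f$ does not contract these metrics}
We claim that
\begin{equation}\label{expand}
\rho_n\le(\rho_{n+1}\circ f)|f'|\quad\text{on }V_{2\delta}\setminus E_n.
\end{equation}
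Put $\sigma=(\rho_{n+1}\circ f)|f'|$ and $v=\log(\rho_n/\sigma)$. By \eqref{lower}, \eqref{cusps} and \eqref{liouville}, on $K\setminus E_n$ we have $\sigma\ge b$ and $v$ is bounded above. On $V_{3\delta}\setminus E_n$ we have $(h_{n+1}\circ f)|f'|^2\ge h_n+H$, so
\[
\Delta v=\rho_n^2-h_n-\sigma^2+(h_{n+1}\circ f)|f'|^2\ge\sigma^2(e^{2v}-1)+H .
\]

Fix $x_0\in V_{2\delta}\setminus E_n$. On $D(x_0,\delta)\subset V_{3\delta}$, define
\[
w(x)=2\log\frac{\delta^2}{\delta^2-|x-x_0|^2}\ge0 .
\]
Since $(be^w-4\delta^{-2}b^{-1})^2\ge0$, our choice of $H$ gives
\[
\Delta w=8\delta^{-2}e^w\le b^2(e^{2w}-1)+H.
\]
So $\Delta(v-w)\ge0$ wherever $v>w$, and $\max(v-w,0)$ is subharmonic on $D(x_0,\delta)\setminus E_n$. It is bounded, so it extends subharmonically over the finite set $E_n$. It vanishes near the boundary circle, where $w\to\infty$. By the maximum principle it vanishes identically. Thus $v(x_0)\le w(x_0)=0$, which is \eqref{expand}.

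\subsection*{Step 3: the punctures}
Fix $\eps\in(0,1)$ with $4\sqrt\eps<b\delta/2$. Call a disc \emph{heavy} if the integral of $\rho_N^2+h_N$ over it is at least $\eps$. For fixed $N$, the radii of heavy discs are bounded below, by integrability.

Choose heavy discs $D_1,D_2,\dots$ for as long as possible, by the following rule. Among the heavy discs disjoint from those already chosen, take one whose radius is at most twice the infimum of their radii. By \eqref{mass}, the process stops after at most $C_1N/\eps$ steps. Let $Q_N$ consist of $P_N$ and the centres of the chosen discs. Then $\#Q_N=O(N)$.

Any heavy disc $D(y,r)$ meets a chosen disc. The first chosen disc that it meets has radius at most $2r$, so its centre is at distance less than $3r$ from $y$. Therefore, if $y\in\C\setminus Q_N$ and
\[
r=\tfrac13\min_{q\in Q_N}|y-q|,
\]
then $D(y,r)$ is not heavy, and its closure misses $P_N$. We keep this $y$ and $r$ in the next two steps.

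\subsection*{Step 4: every radius of $D(y,r/2)$ has $\rho_N$-length at most $4\sqrt\eps$}
We use the potential estimate of Brezis and Merle \cite{BM}. Rescale $D(y,r)$ to $\D$ by putting $\rho(\zeta)=r\rho_N(y+r\zeta)$ and $h(\zeta)=r^2h_N(y+r\zeta)$. Then $\Delta\log\rho=\rho^2-h$ and $\int_\D(\rho^2+h)\,dA<\eps$. For $\zeta\in\D$, put
\[
p(\zeta)=\frac1{2\pi}\int_\D\log\frac2{|\zeta-\omega|}\,h(\omega)\,dA(\omega)\ge0,\qquad q=\log\rho-p.
\]
Then $\Delta q=\rho^2$, so $e^{2q}$ is subharmonic. Also $e^{2q}\le\rho^2$. The mean value inequality gives $e^{q}\le2\sqrt{\eps/\pi}$ on $\D_{1/2}$.

Let $\mu$ be the probability measure on $\D$ proportional to $h\,dA$, or any probability measure on $\D$ if $h\equiv0$. Since $\frac1{2\pi}\int_\D h\,dA\le\frac12$, Jensen's inequality gives
\[
e^{p(\zeta)}\le\int\Bigl(\frac2{|\zeta-\omega|}\Bigr)^{1/2}d\mu(\omega).
\]
So the integral of $e^p$ over a segment of length $1/2$ in $\D$ is at most $2\sqrt2\int_0^{1/4}s^{-1/2}ds=2\sqrt2$. The integral of $\rho=e^qe^p$ over a radius of $\D_{1/2}$ is thus at most $4\sqrt{2\eps/\pi}\le4\sqrt\eps$.

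\subsection*{Step 5: inverse branches}
Suppose that $l\le N$ and that $x,f(x),\dots,f^l(x)=y$ lie in $V$. Put $x_i=f^{l-i}(x)$. For $0\le i\le l$ we construct holomorphic maps $g_i\colon D(y,r/2)\to\C\setminus P_{N-i}$ with
\[
g_i(y)=x_i,\qquad f^i\circ g_i=\mathrm{id},\qquad(\rho_{N-i}\circ g_i)|g_i'|\le\rho_N .
\]
Start with $g_0=\mathrm{id}$, and suppose that $g_i$ is given, with $i<l$. Since $g_i$ omits $P_0$, the point $x_{i+1}$ is not critical. So there is a germ $g_{i+1}$ at $y$ with $g_{i+1}(y)=x_{i+1}$ and $f\circ g_{i+1}=g_i$.

Continue this germ along a radius of $D(y,r/2)$. As long as its values stay in $V_{2\delta}$, they avoid $E_{N-i-1}$, and hence $P_{N-i-1}$. By \eqref{expand},
\[
(\rho_{N-i-1}\circ g_{i+1})|g_{i+1}'|\le(\rho_{N-i}\circ g_i)|g_i'|\le\rho_N .
\]
By Step 4 and \eqref{lower}, the values trace a path of Euclidean length at most $4\sqrt\eps/b<\delta/2$ starting in $V_\delta$. So they stay in $V_{3\delta/2}$.

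If the continuation exists up to, but not including, an interior point of the radius, then the path has a limit in $V_{3\delta/2}$ there. This limit is not a critical point, because $g_i$ omits $P_0$. So the continuation extends further. Thus the germ continues along every radius, and defines the required map $g_{i+1}$.

The map $g_l$ is the inverse branch we want, on the Euclidean disc $D(y,r/2)$. The spherical distance $d(y,Q_N)$ is at most $3r$ and at most $\pi/2$. Since $V$ is bounded, there is $\theta>0$, depending only on $V$, with $B(y,\theta\,d(y,Q_N))\subset D(y,r/2)$. This proves Proposition \ref{punctures}(b), and (a) follows by enlarging $Q_N$ as explained there. The proof of Theorem \ref{main} is complete. \qed

\section{Proofs of the corollaries}

Nonconstant holomorphic maps preserve Lebesgue measurability and zero area under both images and preimages.

\begin{proof}[Proof of Corollary \ref{conservative}]
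We have $0\in\mathcal T(x)$ for $x\in X$. An integer $k$ belongs to $\mathcal T(x)$ if and only if $f^{n+k}(x)\in f^n(X)$ for all large $n$. Hence
\[
f^p(x)=f^q(x')\quad\Longrightarrow\quad\mathcal T(x)-p=\mathcal T(x')-q .
\]
If in addition $\mathcal T(x)$ and $\mathcal T(x')$ have the same finite maximum, or the same finite minimum, then $p=q$. So, for each $k\in\mathbb Z$, the measurable sets
\[
\{x\in X:\sup\mathcal T(x)=k\},\qquad\{x\in X:\inf\mathcal T(x)=k\}
\]
are wandering. By Theorem \ref{main}, they have zero area.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
(a) Let $X$ be measurable and wandering. By Theorem \ref{main}, $X\cap J$ has zero area. Suppose the assertion fails. By Sullivan's theorem \cite{Sul} and the classification of periodic Fatou components \cite{Mil}, some $f^n(X)$ meets a Siegel disc or a Herman ring in a set of positive area. The return map to this domain preserves a finite measure equivalent to area. Poincar\'e recurrence then contradicts the wandering property.

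(b) Let $S$ be the set in question; it is a Borel set. If $S$ is wandering, apply Theorem \ref{main}. Otherwise $f^a(y)=f^{a+q}(y')$ for some $y,y'\in S$, $a\ge0$ and $q\ge1$. Then $d(f^n(x),f^{n+q}(x))\to0$.

The sequence $f^{qn}(x)$ thus accumulates only at the finitely many fixed points of $f^q$, and the distance between consecutive terms tends to $0$. So it converges to one fixed point $p\in J$. The $f^q$-orbit of every point of $S$ also converges to $p$.

An orbit in $J$ that converges to a fixed point must land on it. This is clear for repelling points, and follows from the flower theorem for parabolic points \cite{Mil}. For irrationally indifferent points it is P\'erez-Marco's theorem \cite{PM} that no orbit converges to such a point without landing on it. Hence $S$ is countable.
\end{proof}

\end{document}
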